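\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label={(\arabic*)}}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\code}{code}
\DeclareMathOperator{\can}{can}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Y}{\mathfrak{Y}}

\begin{document}

\title{Choiceless hypergraph canonization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a hypergraph on $n$ vertices, or a relational structure of any fixed signature on $n$ points, can be put in canonical form in time $2^{O(n)}$ without making arbitrary choices. More precisely, fixed-point logic with counting canonizes finite Boolean algebras with arbitrary additional relations. It follows that Choiceless Polynomial Time captures polynomial time on substructures of logarithmic size in every signature, removing the restriction to arity two in a theorem of Laubner. It also follows that colored hypercubes have bounded Weisfeiler--Leman dimension.

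The proof rests on a new fact about permutation groups: the vertices of any hypergraph can be colored with $288$ colors so that the surviving automorphisms are exactly those of a labeled rooted forest.
\end{abstract}

\maketitle

\section{Introduction}

Algorithms routinely make arbitrary choices, of a first vertex, a pivot, or a set of generators, even when the answer is independent of them. How much does it cost to do without?

This question goes back to the search, begun by Chandra and Harel~\cite{CH}, for a logic expressing exactly the polynomial-time properties of unordered structures. Two symmetric models of computation have been studied especially closely. The first is fixed-point logic with counting. It falls short of polynomial time, by the theorem of Cai, F\"urer, and Immerman~\cite{CFI}, but it suffices for graphs with an excluded minor~\cite{grohe} or of bounded rank width~\cite{GN}. The second is the stronger Choiceless Polynomial Time of Blass, Gurevich, and Shelah~\cite{BGS1,BGS2}, which according to a recent preprint~\cite{openai} also falls short.

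So choices cannot be eliminated for free. On a structure with $n$ points they can always be eliminated at a cost of about $n!$, by trying all orderings in parallel. In this paper we reduce the cost to $2^{O(n)}$.

\subsection{Definitions}

Throughout, $V$ is a nonempty finite set and $[n]=\{1,\dots,n\}$. Permutations of $V$ act on functions on $V$ by $(gx)(v)=x(g^{-1}v)$, and $G_x$ is the stabilizer of $x$ in $G$. For $B\subseteq V$ we regard $\Sym(B)$ and $\Alt(B)$ as subgroups of $\Sym(V)$ fixing every point outside $B$. If $F\subseteq[q]^V$ then $\Aut(F)$ is the setwise stabilizer of $F$ in $\Sym(V)$. The \emph{orbitals} of $G\le\Sym(V)$ are its orbits on $V^2$.

A \emph{Boolean structure} over $V$ is a structure of the form
\[
 (2^V,\subseteq,R_1,\dots,R_m),\qquad R_j\subseteq(2^V)^{r_j}.
\]
Its \emph{signature} is $(r_1,\dots,r_m)$. Isomorphisms of Boolean structures are induced by bijections of the ground sets. A hypergraph, or equivalently the truth table of a Boolean function, is a Boolean structure of signature $(1)$. An ordinary relational structure on $V$ becomes a Boolean structure when points are identified with singletons.

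\emph{Fixed-point logic with counting} (FPC) extends first-order logic by inflationary fixed points, an ordered sort of numbers, and terms for the sizes of definable sets; see \cite{otto,grohe}. We say that FPC \emph{canonizes} a class of structures if there are formulas, with only number variables free, which define in each member of the class an isomorphic copy of it on an initial segment of the numbers. The copy then depends only on the isomorphism type. In this situation the Immerman--Vardi theorem~\cite{immerman,vardi} implies that FPC \emph{captures polynomial time} on the class: every isomorphism-invariant polynomial-time property is expressed by a sentence.

\emph{Choiceless Polynomial Time} (CPT), always with counting, consists of programs which build hereditarily finite sets over the points of the input. They may operate on all members of a set in parallel but may not pick one out, and both the number of steps and the number of sets built are polynomially bounded. Such a program can evaluate any FPC formula on a structure it has built. See \cite{GG} for a survey.

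\subsection{The theorems of Luks and Laubner}

When choices are allowed, the factorial bound for hypergraph isomorphism was broken by Luks~\cite{luks}. The extension to canonical forms came twenty years later, and is due to Schweitzer and Wiebking~\cite{SW}.

\begin{theorem}[Luks, Schweitzer--Wiebking]
Hypergraphs on $n$ vertices can be tested for isomorphism, and put in canonical form, in time $2^{O(n)}$.
\end{theorem}

Both algorithms compute with cosets of permutation groups, stored by means of generators and representatives. There is in general no invariant way to select these.

For choiceless computation the problem is usually phrased in terms of small substructures. Let $A$ be a structure with a distinguished subset $U$, and let $A[U]$ be the induced substructure. Blass, Gurevich, and Shelah~\cite{BGS1} observed that CPT decides every polynomial-time property of $A[U]$ provided that $|U|!\le|A|$, which allows $|U|$ to be about $\log|A|/\log\log|A|$. Laubner~\cite{laubner}, building on a combinatorial algorithm of Corneil and Goldberg~\cite{CG}, improved this for graphs.

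\begin{theorem}[Laubner]\label{thm:laubner}
If all relations have arity at most $2$ and $|U|=O(\log|A|)$ then CPT decides every isomorphism-invariant polynomial-time property of $A[U]$.
\end{theorem}

This leaves the problem of higher arity, which to our knowledge has remained open even for one ternary relation. The usual remedy of encoding structures as graphs is useless here. There are $2^{\Theta(n^3)}$ nonisomorphic ternary relations on $n$ points, so any encoding needs $\Omega(n^{3/2})$ vertices, and $2^{n^{3/2}}$ is worse than $n!$.

\subsection{Forests}

We solve this problem in a strong form. The relations may be relations between subsets rather than points, and once the power set is available the weaker logic FPC is enough.

\begin{theorem}\label{thm:main}
For every signature, FPC canonizes the Boolean structures of that signature. In particular it captures polynomial time on them.
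\end{theorem}

\begin{corollary}\label{cor:cpt}
Fix any finite relational signature and any $a>0$. There is a CPT program which computes a canonical copy of $A[U]$ whenever $|U|\le a\log|A|$. On such inputs CPT decides every isomorphism-invariant property of $A[U]$ that is decidable in time $2^{O(|U|)}$.
\end{corollary}

Two further consequences can be stated without logic. A \emph{colored cube} is a coloring of the ordered pairs of elements of $\{0,1\}^n$, with any number of colors, such that the edge relation of the hypercube is a union of color classes. For example, any binary code gives a colored cube, by coloring the diagonal.

\begin{corollary}\label{cor:wl}
There is an absolute constant $k$ such that, for every colored cube $\X$, the $k$-dimensional Weisfeiler--Leman algorithm
\begin{enumerate}
\item distinguishes $\X$ from every pair-colored set not isomorphic to $\X$, and
\item partitions the pairs into the orbitals of $\Aut(\X)$.
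\end{enumerate}
Assertion \textup{(2)} fails for $k=2$.
\end{corollary}

A circuit whose inputs describe a structure on $[n]$ is \emph{symmetric} if the action of each element of $\Sym(n)$ on the inputs extends to an automorphism of the circuit fixing the output.

\begin{corollary}\label{cor:circuits}
Let $f$ be an isomorphism-invariant Boolean function of hypergraphs on $[n]$, or of structures on $[n]$ of a fixed signature. If $f$ has a Boolean circuit of size $s$ then it has a symmetric threshold circuit of size $s+2^{O(n)}$.
\end{corollary}

Here $2^{O(n)}$ is best possible, since some polynomial-time graph properties have no symmetric threshold circuits of size $2^{o(n)}$ (see \cite{CFI,DW}).

To prove Theorem~\ref{thm:main} we follow Luks's dynamic programming over subcubes, but we replace each coset with a forest. In this paper a \emph{forest} on $V$ is always rooted and labeled: it consists of a partial function $p$ from $V$ to $V$ without cycles, the \emph{parent map}, and a label for each point. A \emph{forest group} is the automorphism group of a forest on $V$. The following result is the heart of the paper.

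\begin{theorem}\label{thm:forest}
Let $q\ge2$ and $F\subseteq[q]^V$. There is a coloring $\chi\in[144q]^V$ such that $\Aut(F)_\chi$ is a forest group.
\end{theorem}

There are only $2^{O(n)}$ such colorings, so we can afford to try them all. Given a suitable one, $F$ is a union of orbits of a forest group, and these orbits have canonical names.

Theorem~\ref{thm:forest} belongs to a line of results about colorings with trivial stabilizer. By work of Cameron, Neumann, and Saxl~\cite{CNS}, Seress~\cite{seress}, and Dolfi~\cite{dolfi}, four colors suffice for any primitive group not containing the alternating group. Duyan, Halasi, and Mar\'oti~\cite{DHM} showed that $48|G|^{1/n}$ colors suffice for a transitive group $G$ of degree $n$. We use one of their theorems, and also their method of contracting blocks while enlarging the set of colors. The difference is that large symmetric groups cannot be destroyed with boundedly many colors, so we must keep them and control exactly what remains. Through \cite{DHM}, our results depend on the classification of finite simple groups.

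\section{Closed groups}

The groups $\Aut(F)$ are determined by their orbits on colorings (see \cite{HMPW} for background on this closure property). For the sake of an induction we let the number of colors vary from point to point. Given $q:V\to\{2,3,\dots\}$, write $[q]^V$ for the set of functions $x$ on $V$ with $x(v)\in[q(v)]$ for all $v$. The stabilizer $\Sym(V)_q$ acts on this set.

\begin{definition}
A group $G\le\Sym(V)_q$ is \emph{$q$-closed} if it contains every $g\in\Sym(V)_q$ such that $gx\in Gx$ for all $x\in[q]^V$.
\end{definition}

\begin{lemma}\label{lem:closed}
Let $G\le\Sym(V)_q$.
\begin{enumerate}
\item If $g\in\Sym(V)_q$ and $gx\in Gx$ for all $x\in[q]^V$ then $gv\in Gv$ for all $v\in V$.
\item If $G$ is $q$-closed then so is $G_\psi$, for any function $\psi$ on $V$.
\item If $q$ is constant and $F\subseteq[q]^V$ then $\Aut(F)$ is $q$-closed.
\end{enumerate}
\end{lemma}

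\begin{proof}
(1) Take $x$ equal to $2$ at $v$ and $1$ elsewhere.

(2) Suppose $gx\in G_\psi x$ for all $x$. Then $g\in G$ since $G$ is closed, and $g$ preserves $\psi$ by (1) applied to $G_\psi$.

(3) The set $F$ is a union of $\Aut(F)$-orbits.
\end{proof}

By part (3), Theorem~\ref{thm:forest} is a special case of the next proposition, whose proof occupies this section.

\begin{proposition}\label{prop:forest}
If $G$ is $q$-closed then $G_\chi$ is a forest group for some $\chi\in[144q]^V$.
\end{proposition}

\subsection{Blocks}

We quote the following result \cite[Theorem~2.8]{DHM}.

\begin{theorem}[Duyan--Halasi--Mar\'oti]\label{thm:dhm}
Suppose $P\le\Sym(S)$ has a transitive normal subgroup which is a direct product of isomorphic simple groups. Then either $P\ge\Alt(S)$ or some $\psi\in[12]^S$ has trivial stabilizer in $P$.
\end{theorem}

The staircase coloring in the next proof is borrowed from \cite[Lemma~2.6]{DHM}.

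\begin{lemma}\label{lem:blocks}
Let $G\le\Sym(V)$ be nontrivial. There is a nonempty $G$-invariant family $\B$ of disjoint subsets of $V$, all of the same size $d\ge2$, such that one of the following holds.
\begin{enumerate}
\item There is some $\psi\in[12]^V$, constant outside $\bigcup\B$, such that any element of $G_\psi$ fixing a member of $\B$ setwise fixes it pointwise.
\item $G$ is transitive on $\B$, $d\ge13$, and $\Alt(B)\le G$ for every $B\in\B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be a minimal normal subgroup of $G$, so $M=T_1\times\dots\times T_k$ for some isomorphic simple groups $T_i$. For each $M$-orbit $S$ with $|S|\ge2$, let $M^S$ and $P_S$ be the groups induced on $S$ by $M$ and by the setwise stabilizer of $S$ in $G$. Then $M^S$ is a transitive normal subgroup of $P_S$ and a direct product of isomorphic simple groups.

Suppose some such $S$ has a $12$-coloring with trivial stabilizer in $P_S$. Let $\B=\{gS:g\in G\}$. These sets are $M$-orbits, so they are disjoint, and each $B\in\B$ has a $12$-coloring with trivial stabilizer in $P_B$. Combining these colorings gives (1).

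Otherwise, by Theorem~\ref{thm:dhm}, every nontrivial $M$-orbit $S$ satisfies $|S|\ge13$ and $P_S\ge\Alt(S)$, and therefore $M^S=\Alt(S)$. Hence there is some $m\ge13$ such that $T_i\cong\Alt(m)$, all nontrivial $M$-orbits have size $m$, and exactly one $T_i$ acts nontrivially on each of them. Let $U_i$ be the set of points moved by $T_i$. The sets $U_i$ are disjoint, and $G$ permutes them transitively because it permutes the $T_i$ transitively.

Call the $T_i$-orbits in $U_i$ \emph{rows}, and let $t$ be the number of rows in $U_i$. If $t=1$ then $T_i=\Alt(U_i)$ and (2) holds with $\B=\{U_1,\dots,U_k\}$. Assume $t\ge2$. Since $\Alt(m)$ has a unique conjugacy class of subgroups of index $m$, the stabilizer in $T_i$ of a point of $U_i$ fixes exactly one point in each row of $U_i$. Grouping the points of $U_i$ by their stabilizers therefore gives $m$ \emph{columns}, each meeting each row of $U_i$ once. Elements of $G$ map rows to rows and columns to columns.

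If $t\le m$ call the rows \emph{long} and the columns \emph{short}, and if $t>m$ do the reverse. Let $d=\min(t,m)$ and let $\B$ be the family of all short lines. Each $U_i$ has $d$ long lines, each with at least $d$ points. Enumerate them and mark $j$ points on the $j$th. Let $\psi$ be $2$ on the marked points and $1$ elsewhere. If $g\in G_\psi$ fixes a short line $B\subseteq U_i$ then it fixes $U_i$, so it fixes every long line of $U_i$, so it fixes $B$ pointwise. Thus (1) holds.
\end{proof}

\subsection{Contraction}

We intend to contract each block $B$ to a point. To do so we number its points and write them as $(B,1),\dots,(B,d)$, so that the restriction $x|_B$ of a coloring is a $d$-tuple. Write
\[
 \Omega_B=\prod_{i=1}^d[q(B,i)].
\]
Part (4) of the next lemma is what keeps the constant $144$ from growing in the induction.

\begin{lemma}\label{lem:prepare}
Let $G$ be nontrivial and $q$-closed. We can write $V=(\B\times[d])\sqcup Z$, where $\B\ne\emptyset$ and $d\ge2$, and find a group $L\le\Sym(d)$, a $q$-closed subgroup $H\le G$, and sets $A_B\subseteq\prod_{i=1}^d[144q(B,i)]$ depending only on the $H$-orbit of $B\in\B$, such that
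\begin{enumerate}
\item $L^\B\le H\le(L\wr\Sym(\B))\times\Sym(Z)$;
\item the members of $A_B$ lie in distinct $L$-orbits, and the stabilizer in $L$ of each member is the product of the symmetric groups on the parts of some partition of $\{2,\dots,d\}$;
\item if $\chi\in[144q]^V$ and $\chi|_B\in A_B$ for all $B\in\B$ then $G_\chi\le H$;
\item $|A_B|\ge144\,|\Omega_B/L|$.
\end{enumerate}
\end{lemma}

Note that $L$ does act on $\Omega_B$, since $L^\B$ preserves $q$.

\begin{proof}
Take $\B$ and $d$ from Lemma~\ref{lem:blocks} and let $Z=V\setminus\bigcup\B$, a $G$-invariant set.

\emph{Case 1: Lemma~\ref{lem:blocks}(1) holds.}
Let $L=1$ and $H=G_\psi$, which is $q$-closed by Lemma~\ref{lem:closed}. Number the points of one block in each $H$-orbit and transport the numbering by $H$. This is unambiguous, because an element of $H$ fixing a block fixes it pointwise, and it gives (1). Let $A_B$ consist of all tuples $a\in\prod_i[144q(B,i)]$ such that
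\begin{equation}\label{eq:congruence}
 a_i\equiv\psi(B,i)\pmod{12}\qquad(i\in[d]).
\end{equation}
This set depends only on the $H$-orbit of $B$, since $H$ preserves $q$, $\psi$, and the numbering. Part (2) is trivial. If $\chi$ is as in (3) then $G_\chi$ preserves $Z$ and the residues of $\chi$, so it preserves $\psi$. Finally $|A_B|=12^d|\Omega_B|\ge144|\Omega_B|$.

In the remaining cases Lemma~\ref{lem:blocks}(2) holds. Then $G$ is transitive on $\bigcup\B$, so $q$ has a constant value $s$ there. Number the points of each block arbitrarily. Either $G$ contains $\Sym(B)$ for all $B\in\B$ or it does so for none.

\emph{Case 2: $\Sym(B)\le G$ for all $B$.}
Let $\psi$ be $2$ at the points $(B,1)$ and $1$ elsewhere. Let $H=G_\psi$ and $L=\Sym(\{2,\dots,d\})$. Then $H$ is $q$-closed and (1) holds. Let $A_B$ consist of the tuples $a\in[144s]^d$ satisfying \eqref{eq:congruence} and $a_2\le\dots\le a_d$. Part (2) is clear, and (3) follows as in Case~1. Counting multisets,
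\[
 \frac{|A_B|}{|\Omega_B/L|}
 =\frac{12s\binom{12s+d-2}{d-1}}{s\binom{s+d-2}{d-1}}
 =12\prod_{j=0}^{d-2}\frac{12s+j}{s+j}\ge144.
\]

\emph{Case 3: $\Sym(B)\not\le G$ for all $B$.}
We first claim that $d\le s$. If not, every $x\in[q]^V$ is fixed by some transposition $t_x\in\Sym(B)$. For odd $g\in\Sym(B)$ we then have $gx=gt_xx\in\Alt(B)x\subseteq Gx$ for all $x$. Since $G$ is $q$-closed this gives $g\in G$, a contradiction.

Let $L=\Alt(d)$ and
\[
 H=G\cap\bigl((L\wr\Sym(\B))\times\Sym(Z)\bigr).
\]
Then (1) holds. To see that $H$ is $q$-closed, suppose $g\in\Sym(V)_q$ and $gx\in Hx$ for all $x\in[q]^V$. Certainly $g\in G$. Given $B\in\B$, define $x$ by $x(B,i)=i$ and $x=1$ outside $B$. As $d\le s$ we have $x\in[q]^V$, so $gx=hx$ for some $h\in H$. Now $h^{-1}g$ fixes $(B,2),\dots,(B,d)$ and permutes the blocks, so it also fixes $(B,1)$. Thus $g$ agrees on each block with some element of $H$, whence $g\in H$.

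Let $A_B$ be the set of strictly increasing tuples in $[144s]^d$. Then (2) holds, with trivial stabilizers. If $\chi$ is as in (3) then $G_\chi$ preserves the numbering of the points in the blocks, so $G_\chi\le H$. Finally, using $d\le s$,
\[
 |A_B|=\binom{144s}{d}\ge\frac{(143s)^d}{d!},
 \qquad
 |\Omega_B/L|\le2\binom{s+d-1}{d}\le\frac{2(2s)^d}{d!},
\]
and $\frac12(143/2)^d\ge144$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:forest}]
We use induction on $|V|$. The trivial group is a forest group (take isolated roots with distinct labels), so assume $G\ne1$ and apply Lemma~\ref{lem:prepare}. Let $V'=\B\sqcup Z$, so that $|V'|<|V|$, and let $H'$ be the group induced by $H$ on $V'$. For $g\in\Sym(\B)\times\Sym(Z)$ define $\hat g\in\Sym(V)$ by $\hat g(B,i)=(gB,i)$ and $\hat gz=gz$. By Lemma~\ref{lem:prepare}(1),
\[
 H=\{\ell\hat h:\ell\in L^\B,\ h\in H'\}.
\]
In particular $\hat h$ preserves $q$ for $h\in H'$, so $\Omega_B$ depends only on the $H'$-orbit of $B$.

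Put $q'(B)=|\Omega_B/L|\ge2$ for $B\in\B$ and $q'(z)=q(z)$ for $z\in Z$. Identify $\Omega_B/L$ with $[q'(B)]$, in the same way for all $B$ in an $H'$-orbit. Replacing each $x|_B$ with its $L$-orbit defines a map $x\mapsto x'$ from $[q]^V$ to $[q']^{V'}$ whose fibers are the $L^\B$-orbits. If $g\in\Sym(V')$ preserves every $H'$-orbit on $V'$ then $\hat g$ preserves $q$ and $(\hat gx)'=gx'$.

We claim that $H'$ is $q'$-closed. Suppose $g\in\Sym(V')_{q'}$ and $gy\in H'y$ for all $y\in[q']^{V'}$. By Lemma~\ref{lem:closed}(1), $g$ preserves every $H'$-orbit on $V'$. For each $x\in[q]^V$ there is some $h\in H'$ such that
\[
 (\hat gx)'=gx'=hx'=(\hat hx)',
\]
and so $\hat gx\in L^\B\hat hx\subseteq Hx$. As $H$ is $q$-closed, $\hat g\in H$, and hence $g\in H'$.

By induction there are $\chi'\in[144q']^{V'}$ and a forest $\Phi'$ on $V'$ such that $H'_{\chi'}=\Aut(\Phi')$. Enumerate $A_B$, in the same way for all $B$ in an $H'$-orbit. Define $\chi\in[144q]^V$ by $\chi|_Z=\chi'|_Z$ and by taking $\chi|_B$ to be member number $\chi'(B)$ of $A_B$. This member exists by Lemma~\ref{lem:prepare}(4). Let $L_B$ be its stabilizer in $L$.

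By Lemma~\ref{lem:prepare}(3), $G_\chi=H_\chi$. If $\ell\hat h\in H$ fixes $\chi$ then $\chi|_B$ and $\chi|_{hB}$ are $L$-equivalent members of $A_B=A_{hB}$, so they are equal, and $\chi'(B)=\chi'(hB)$. It follows that
\begin{equation}\label{eq:stabilizer}
 G_\chi=\Bigl\{\ell\hat h:\ell\in\prod_{B\in\B}L_B,\ h\in\Aut(\Phi')\Bigr\}.
\end{equation}

Construct a forest $\Phi$ on $V$ from $\Phi'$ by identifying each vertex $B\in\B$ with $(B,1)$ and giving it the additional children $(B,2),\dots,(B,d)$. Label the child $(B,i)$ by the $L_B$-orbit of $i$, these labels being distinct from all labels of $\Phi'$. Every automorphism of $\Phi$ restricts to an automorphism of $\Phi'$. Conversely, if $h\in\Aut(\Phi')$ then $L_{hB}=L_B$ for all $B$, so $\hat h\in\Aut(\Phi)$. By Lemma~\ref{lem:prepare}(2), the automorphisms of $\Phi$ fixing $\Phi'$ pointwise form the group $\prod_BL_B$. Comparing with \eqref{eq:stabilizer} gives $\Aut(\Phi)=G_\chi$.
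\end{proof}

\begin{remark}
The number of colors must grow linearly with $q$, and in particular closedness cannot be dropped. Indeed, $\Alt(q)$ in its natural action is $q$-closed. A forest group containing a $3$-cycle contains a transposition, since the three points must be sibling leaves with equal labels. Hence if $\Alt(q)_\chi$ is a forest group then $\chi$ uses no color three times.
\end{remark}

\section{Canonization}

\subsection{Computing in FPC}

Fix a Boolean structure over $V$ and let $n=|V|$. The universe has $2^n$ elements, so ``polynomial'' now means $2^{O(n)}$. By a \emph{parameter} we mean a tuple of elements of $2^V$ whose length is bounded in terms of the signature. Points of $V$ are parameters, being the atoms of $(2^V,\subseteq)$. So are functions from $V$ to a fixed finite set. Formulas can therefore quantify over such functions and count them.

A \emph{table} is a family of strings $s(a)$ over a fixed alphabet, of length $2^{O(n)}$, indexed by parameters $a$. It is \emph{definable} if FPC formulas specify the $j$th symbol of $s(a)$ in terms of $a$ and a tuple of number variables representing $j$. Lists are written with brackets and commas. We use three standard closure properties (see \cite{otto,grohe}).
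\begin{enumerate}[label=(F\arabic*)]
\item A polynomial-time function can be applied entrywise to boundedly many definable tables. This is the Immerman--Vardi theorem, applied to the number sort.
\item If $s(a,b)$ is a definable table and $\theta(a,b)$ is a formula, then the lexicographically sorted list, with repetitions, of the strings $s(a,b)$ such that $\theta(a,b)$ holds is a definable table in $a$. Indeed, the positions of a string in the list are found by counting. In particular the least string is definable.
\item A table can be defined by recursion on a definable integer rank of its parameter, provided that the entries obey a uniform length bound $2^{O(n)}$. One inflationary fixed point fills in the entries rank by rank.
\end{enumerate}

From now on labels are strings. A family of forests on $V$, indexed by parameters, is \emph{definable} if the parent relation is definable and the labels form a definable table.

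Define the code of a vertex of a forest to be the pair consisting of its label and the sorted list of the codes of its children. Let $\code(\Phi)$ be the sorted list of the codes of the roots of $\Phi$. This is the usual complete isomorphism invariant of forests. Its length is linear in $n$ plus the total length of the labels, and a copy of $\Phi$ on $[n]$ can be recovered from it in polynomial time. For a definable family of forests the codes form a definable table, by (F1)--(F3) with recursion on height; this goes back to Immerman and Lander~\cite{IL}. For a coloring $x$ of $V$ we write $\code(\Phi,x)$ for the code obtained after pairing the label of each point $v$ with $x(v)$. Thus
\begin{equation}\label{eq:code}
 \code(\Phi,x)=\code(\Phi,y)\iff y\in\Aut(\Phi)x.
\end{equation}

\subsection{Two lemmas about forests}

The first lemma does the work that coset intersection does in Luks's algorithm. The device of specifying a depth-first search tree by a few sets is familiar from monadic second-order logic; see Courcelle~\cite{courcelle}.

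\begin{lemma}\label{lem:two}
Let $\Phi_0,\Phi_1$ be forests on $V$ and let $\mu$ be a labeling of $V$, all definable from a parameter $a$. There is a definable table whose entry at $a$ is an isomorphic copy of $(\Phi_0,\Phi_1,\mu)$ on $[n]$, depending only on the isomorphism type of this triple.
\end{lemma}

\begin{proof}
Let $p_0,p_1$ be the parent maps and let $\Gamma$ be the graph on $V$ whose edges are the pairs $\{v,p_e(v)\}$ for $e\in\{0,1\}$. Call a rooted spanning forest $T$ of $\Gamma$ \emph{normal} if, for each edge of $\Gamma$, one end is an ancestor of the other in $T$. Depth-first search shows that normal forests exist. Any $T$ is specified by three subsets of $V$, namely its set of roots and the two sets $\{v:\{v,p_e(v)\}\in T\}$. Reachability and distance are definable, so FPC can test whether three sets specify a normal forest, and if so can define its parent map.

Given a normal $T$, label each point $v$ with its labels in $\Phi_0$, $\Phi_1$, and $\mu$, followed by the truth values of
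\[
 p_0(v)=u,\qquad p_1(v)=u,\qquad p_0(u)=v,\qquad p_1(u)=v
\]
for each proper ancestor $u$ of $v$ in $T$, in order of depth. By normality this records all of $p_0$ and $p_1$. Hence from $\code(T)$ we can compute a copy of $(\Phi_0,\Phi_1,\mu)$ on $[n]$. Take the least copy over all normal $T$, using (F1) and (F2). Isomorphic triples give the same set of codes, and so the same copy.
\end{proof}

The second lemma recovers a forest from its automorphism group. Let $K\le\Sym(V)$ be any group, and suppose we are given a linear order on its orbitals. List the orbits of $K$ on $V$ as $O_1,\dots,O_t$ in nondecreasing order of size, breaking ties by the order of the diagonal orbitals. Say that $O_i$ \emph{covers} $O_j$ if some orbital is the graph of a map $O_i\to O_j$, or equivalently if there is a $K$-equivariant map $O_i\to O_j$. Such a map is surjective, with fibers of equal size.

Define a forest $\Phi(K)$ as follows. The points of $O_i$ have label $i$. If $O_i$ covers no $O_j$ with $j<i$ then its points are roots. Otherwise take the largest such $j$, and let the parent map on $O_i$ be the first orbital which is the graph of a map $O_i\to O_j$. Clearly $K\le\Aut(\Phi(K))$, and $\Phi(K)$ is FPC-definable from the ordered partition of $V^2$ into orbitals.

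\begin{lemma}\label{lem:recover}
If $K$ is a forest group then $\Aut(\Phi(K))=K$.
\end{lemma}

\begin{proof}
Call a forest \emph{adapted} if it is $K$-invariant and its label classes are the $K$-orbits. Then $\Phi(K)$ is adapted. If $K=\Aut(\Psi)$ then relabeling $\Psi$ by the $K$-orbits does not change its automorphism group, so we may assume $\Psi$ is adapted too. It suffices to prove $|\Aut(\Phi(K))|\le|\Aut(\Psi)|$.

In an adapted forest, let $m_i$ be the size of the orbit containing the parents of the points of $O_i$, or $1$ if these points are roots. Points with the same label have isomorphic subtrees, so the automorphism group has order
\begin{equation}\label{eq:order}
 \prod_{i=1}^t\bigl((|O_i|/m_i)!\bigr)^{m_i}.
\end{equation}
Call two orbits \emph{equivalent} if they are isomorphic as $K$-sets, that is, if they have the same size and one covers the other. We compare the contributions of each equivalence class to \eqref{eq:order}. Orbits of size $1$ contribute $1$. Consider a class of orbits of size $s>1$, and let $m$ be the largest size of a smaller orbit that they cover, or $1$ if there is none.

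In $\Phi(K)$, the first orbit in the class has $m_i=m$ and all the others have $m_i=s$. The class therefore contributes exactly $((s/m)!)^m$. In $\Psi$, take an orbit $O_i$ of least depth in the class. Its points are roots or have their parents in an inequivalent, hence smaller, orbit covered by $O_i$. Thus $m_i\le m$. Since $(u!)^{1/u}$ increases with $u$, this orbit alone contributes
\[
 ((s/m_i)!)^{m_i}\ge((s/m)!)^m.\qedhere
\]
\end{proof}

\subsection{The recursion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume there is just one relation. Indeed, $R_1,\dots,R_m$ can be padded to a common arity, tagged with distinct tuples in $\{\emptyset,V\}^m$, and replaced with their union. Identifying subsets with indicator functions, we then have a set $F\subseteq\Sigma^V$, where $\Sigma=\{0,1\}^r$ for some fixed $r\ge1$. Let $q=2^r$ and $c=144q$.

A \emph{pattern} is a function $\varphi:V\to\{0,1,*\}^r$. Let $F_\varphi$ be the set of $x\in F$ which agree with $\varphi$ at every position $(v,i)\in V\times[r]$ where $\varphi$ does not have a star. For each pattern $\varphi$ and each $\chi\in[4c]^V$ consider the triple
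\[
 X(\varphi,\chi)=(\varphi,\chi,F_\varphi).
\]
We will define a table $\can(\varphi,\chi)$ such that
\begin{enumerate}[(a)]
\item $\can(\varphi,\chi)$ is an isomorphic copy of $X(\varphi,\chi)$ on $[n]$, and
\item $\can(\varphi,\chi)$ depends only on the isomorphism type of $X(\varphi,\chi)$.
\end{enumerate}
The third component is written as a truth table, so all entries have length $O(q^n)$. The theorem follows by taking $\varphi$ to consist of stars and $\chi=1$.

We use (F3), the rank being the number of stars in $\varphi$. If there are none then $F_\varphi$ is $\emptyset$ or $\{\varphi\}$. In this case we sort the pairs $(\varphi(v),\chi(v))$ and record which alternative holds.

Now suppose $\varphi$ has a star at $(v,i)$. For $e\in\{0,1\}$ let $\varphi_e$ be obtained by replacing that star with $e$, so that $F_\varphi=F_{\varphi_0}\cup F_{\varphi_1}$. For $\psi\in[c]^V$ let
\[
 K(\varphi_e,\psi)=\Aut(X(\varphi_e,\psi)).
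\]
For $u,w\in V$ define $\psi^{uw}=\psi+c1_{\{u\}}+2c1_{\{w\}}\in[4c]^V$. By (a) and (b) for $\varphi_e$, we have $\can(\varphi_e,\psi^{uw})=\can(\varphi_e,\psi^{u'w'})$ if and only if $(u,w)$ and $(u',w')$ lie in the same orbital of $K(\varphi_e,\psi)$. Comparing these strings therefore defines the orbitals, together with a linear order on them. Hence the forests
\[
 \Phi(\varphi_e,\psi)=\Phi(K(\varphi_e,\psi))
\]
are definable from entries of smaller rank.

Call $\psi$ \emph{good} for $\varphi_e$ if $F_{\varphi_e}$ is invariant under $\Aut(\Phi(\varphi_e,\psi))$. By \eqref{eq:code} this is a definable condition, since we can quantify over $x,y\in\Sigma^V$. Moreover, good colorings exist. The stabilizer of $\varphi_e$ in $\Aut(F_{\varphi_e})$ is $q$-closed by Lemma~\ref{lem:closed}, so Proposition~\ref{prop:forest} provides some $\psi\in[c]^V$ such that $K(\varphi_e,\psi)$ is a forest group. By Lemma~\ref{lem:recover} this $\psi$ is good.

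Suppose $\psi_0$ and $\psi_1$ are good for $\varphi_0$ and $\varphi_1$. Write $\Phi_e=\Phi(\varphi_e,\psi_e)$, and let $D_e$ be the sorted list of the strings $\code(\Phi_e,x)$ for $x\in F_{\varphi_e}$. By goodness and \eqref{eq:code},
\begin{equation}\label{eq:reconstruct}
 F_\varphi=\{x\in\Sigma^V:\code(\Phi_0,x)\in D_0\ \text{or}\ \code(\Phi_1,x)\in D_1\}.
\end{equation}
Lemma~\ref{lem:two} gives a copy $(\Phi_0',\Phi_1',\varphi',\chi')$ of $(\Phi_0,\Phi_1,\varphi,\chi)$ on $[n]$. By (F1) we can compute
\[
 F'=\{x\in\Sigma^{[n]}:\code(\Phi_0',x)\in D_0\ \text{or}\ \code(\Phi_1',x)\in D_1\}.
\]
By \eqref{eq:reconstruct}, any isomorphism from $(\Phi_0,\Phi_1,\varphi,\chi)$ to its copy maps $F_\varphi$ onto $F'$. Thus $(\varphi',\chi',F')$ is a copy of $X(\varphi,\chi)$. Using (F2), define $\can(\varphi,\chi)$ to be the least such copy over all stars $(v,i)$ and all good $\psi_0,\psi_1$. Then (a) holds.

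It remains to check (b). Let $g$ be an isomorphism from $X(\varphi,\chi)$ to $X(g\varphi,g\chi)$. It maps stars to stars. Since $F_{\varphi_e}$ is determined by $F_\varphi$ and $\varphi_e$, it also maps $X(\varphi_e,\eta)$ to $X(g\varphi_e,g\eta)$ for every $\eta\in[4c]^V$. By (b) for smaller rank, $g$ respects the orders on the orbitals, so it maps $\Phi(\varphi_e,\psi)$ to $\Phi(g\varphi_e,g\psi)$, and it maps good colorings to good colorings. The choices $(v,i,\psi_0,\psi_1)$ and $(gv,i,g\psi_0,g\psi_1)$ therefore give the same lists $D_e$ and, by Lemma~\ref{lem:two}, the same copy. Hence the two minima are taken over the same set of strings.
\end{proof}

Note that the number of colors does not accumulate in the recursion. The coloring $\chi$ enters only through Lemma~\ref{lem:two}, and is never passed to an entry of smaller rank.

\section{Applications}

We finish by deducing the three corollaries stated in the introduction.

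\begin{proof}[Proof of Corollary~\ref{cor:cpt}]
We may assume $U\ne\emptyset$. Starting from $P_0=\{\emptyset\}$, a choiceless program can form
\[
 P_{j+1}=P_j\cup\{S\cup\{u\}:S\in P_j,\ u\in U\}.
\]
After $|U|$ steps it has built $2^U$, using $2^{O(|U|)}=|A|^{O(1)}$ sets. It then has the Boolean structure over $U$ in which the relations of $A[U]$ hold between singletons. Evaluating the formulas of Theorem~\ref{thm:main} gives a canonical copy of this structure, and restricting to singletons gives a canonical copy of $A[U]$. The copy is ordered, so the program can simulate a Turing machine on it for $2^{O(|U|)}$ steps.
\end{proof}

For the next proof let $C^k$ be first-order logic with counting quantifiers and $k$ variables. The $k$-dimensional Weisfeiler--Leman algorithm distinguishes the same structures, and the same pairs, as $C^{k+1}$, for $k\ge2$ \cite{CFI}. Also, for each FPC formula there is some $k$ such that, once the free number variables are fixed, the truth of the formula at a tuple depends only on the $C^k$-type of that tuple~\cite{otto}.

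\begin{proof}[Proof of Corollary~\ref{cor:wl}]
Let $\X$ be a colored cube, and let $\Y$ be a pair-colored set which is $C^{k_0}$-equivalent to $\X$, where $k_0\ge2$ is a constant to be chosen. Then $\X$ and $\Y$ use the same colors. Fix an order on these colors. In both structures let $E$ be the union of the colors which make up the edge relation of the cube, and let $R(x,y,x',y')$ mean that the color of $(x,y)$ is at most the color of $(x',y')$. These definitions are quantifier-free, so the two resulting $\{E,R\}$-structures are $C^{k_0}$-equivalent.

Let $\delta$ denote distance with respect to $E$. For a vertex $o$, write $x\le_oy$ if $\delta(o,x)+\delta(x,y)=\delta(o,y)<\infty$. In $\X$, the relations $\le_o$ and $R$ form a Boolean structure of signature $(4)$, up to isomorphism. There is an FPC formula in $o$ stating that $\le_o$ is the order of a Boolean algebra, and by Theorem~\ref{thm:main} there are FPC formulas in $o$ defining the canonical copy of $(\le_o,R)$ when it is. These formulas do not depend on $\X$. Choose $k_0$ so that their values depend only on the $C^{k_0}$-type of $o$.

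Given $o$ in $\X$, there is a vertex of $\Y$ with the same type. Hence there is a bijection from $\X$ to $\Y$ preserving $R$. As the same colors occur in both, it preserves each color. This proves (1) for $k\ge k_0$.

If $(u,w)$ and $(u',w')$ have the same $C^{k_0+2}$-type in $\X$, then individualizing $u,w$ and individualizing $u',w'$ produce $C^{k_0}$-equivalent colored cubes. These are isomorphic by what we have just proved, so the two pairs lie in the same orbital. This proves (2) for $k\ge k_0+1$.

Finally, Eberhard~\cite[Propositions~2.3 and~3.1, Lemma~2.4]{eberhard} constructed association schemes refining the Hamming scheme on $\{0,1\}^8$ whose relations are not the orbitals of any group. Such a scheme is a colored cube which the $2$-dimensional algorithm leaves unchanged, so (2) fails for $k=2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:circuits}]
On a universe of size $N$, an FPC formula with no free element variables, and with fixed values for its number variables, is computed by a $\Sym(N)$-symmetric threshold circuit of size $N^{O(1)}$ (see \cite{AD}). Apply this, with universe $2^{[n]}$, to each bit of the canonical copy given by Theorem~\ref{thm:main}. Substitute constants for the inputs describing $\subseteq$. In the case of an ordinary structure, also substitute $0$ for the inputs indexed by tuples that do not consist of singletons.

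These substitutions are $\Sym(n)$-invariant. We obtain a circuit of size $2^{O(n)}$ computing the canonical copy, on which every element of $\Sym(n)$ acts by an automorphism fixing all the outputs. Feed these outputs into the given circuit for $f$, and extend each automorphism by the identity on the $s$ new gates.
\end{proof}

\end{document}
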